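\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\fa}{\mathfrak{a}}
\newcommand{\db}{\overline{\partial}}\newcommand{\hX}{\widehat{X}}
\newcommand{\hf}{\widehat{f}}\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}\newcommand{\ga}{\gamma}
\newcommand{\ot}{\otimes}\newcommand{\op}{\oplus}
\newcommand{\ex}{\medbreak\noindent\textit{Example. }}
\newcommand{\re}{\medbreak\noindent\textit{Remark. }}
\renewcommand{\ge}{\geqslant}\renewcommand{\le}{\leqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{\Large\bf Complex structures on nilmanifolds and torus bundles}
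\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that every oriented affine $T^{2k}$-bundle over a compact Riemann
surface admits a complex structure when $k\ge2$. As a consequence, 32 of the 34
classes of 6-dimensional nilmanifolds are complex, although only 18 have
invariant complex structures. We show that these 32 are exactly the classes
having a complex structure with a non-constant meromorphic function, and that
such a structure is equivalent to an invariant one if and only if its canonical
bundle is trivial.
\end{abstract}

\section*{Introduction}

A problem of Yau asks whether every compact almost complex manifold of real
dimension at least 6 has a complex structure. Nilmanifolds are parallelizable
and provide a natural test. In dimension 6 they fall into 34 classes according
to their Lie algebra, and Salamon \cite{S} proved that \textit{invariant}
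complex structures exist in exactly 18 cases. As far as we know, no complex
structure of any kind has been found in the remaining 16. Five of these classes
are singled out in \cite{CG} as having no known complex or symplectic
structure, and an instance of the question is recorded as open in \cite{FSW}.

One would also like to know which complex structures on a nilmanifold are
invariant. Ketsetzis and Salamon \cite{KS} determined the homotopy type of the
space of invariant structures on the Iwasawa manifold, and suggested that this
space accounts for the true moduli space. Invariance is now known to persist
under all small deformations \cite{HST}, and in many cases under deformations
in the large \cite{R}. The moduli of invariant structures in dimension 6 are
described in \cite{W}. On the other hand, $T^6$ has non-invariant complex
structures, which arise from a construction of Blanchard, Calabi and Sommese
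\cite{Bl,Cal,So,Cat}. They are families of complex tori with trivial monodromy.
Families of tori with specially chosen monodromy and singular fibres underlie
the recent complex structures on $S^6$ and $T^2\times S^4$ \cite{AC,En,GTY}.

In this paper we show that the monodromy of a family of tori over a curve can
be prescribed at will. Every oriented affine $T^{2k}$-bundle over a compact
Riemann surface is a complex manifold, provided $k\ge2$ (Theorem~\ref{curve}).
The idea is to write down Blanchard's periods in a smooth frame that ignores
the flat structure, and then to remove the resulting error with the help of a
very positive line bundle, in the manner of Donaldson \cite{D}. This settles
the existence question for 14 of the 16 classes, including three of the five in
\cite{CG}, and for the standard filiform nilmanifolds of every even dimension.
In \S3 we obtain a necessary and sufficient condition over any projective base,
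once torus factors may be added. It implies that every nilmanifold with a
metabelian Lie algebra becomes complex after multiplication by a torus.

The last two sections establish a converse in dimension 6. A complex threefold
that is homotopy equivalent to a nilmanifold and has a non-constant meromorphic
function is either a nilmanifold with an invariant structure, or a family of
tori over an elliptic curve (Theorem~\ref{class}). The first possibility is
characterized by the triviality of the canonical bundle. For $T^6$ this
criterion is due to Catanese, Oguiso and Peternell \cite{COP}. We do not decide
whether the two classes missed by our construction are complex, but we prove
that any complex structure on them has only constant meromorphic functions.

\section{Preliminaries}

A nilmanifold is a compact quotient $M=\Gamma\backslash G$ of a
simply-connected nilpotent Lie group by a lattice. We denote the Lie algebra by
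$\g$, and call a tensor on $M$ \textit{invariant} if it is induced by a
left-invariant tensor on $G$. Two complex structures on $M$ are
\textit{equivalent} if they are biholomorphic. An invariant complex structure
has trivial canonical bundle \cite{S,CG}.

We use the following standard facts \cite{Rag}. The lattice determines a
rational structure on $\g$. Every finitely generated torsion-free nilpotent
group $N$ is the fundamental group of a unique nilmanifold $M_N$, whose
dimension is the Hirsch length of $N$. A surjection $\Gamma\to\Z^r$ with kernel
$N$ is induced by a fibre bundle $M\to T^r$ with fibre $M_N$. Finally,
invariant forms compute the de Rham cohomology of $M$ (Nomizu's theorem).

The algebra $\g$ is \textit{metabelian} if $\g'=[\g,\g]$ is abelian. In the
list of 34 algebras in \cite{S}, only
\begin{equation}\label{two}
(0,0,12,13,14,34+52),\qquad(0,0,12,13,14+23,34+52)
\end{equation}
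fail to be metabelian. Here the entries are $de^1,\ldots,de^6$, and $ij$ stands
for $e^i\wedge e^j$.

An \textit{affine torus bundle} $p\colon M\to B$ is a bundle with fibre
$T^r=\R^r/\Z^r$ and transition maps $x\mapsto Ax+b$, in which $A\in GL(r,\Z)$
and $b$ is a smooth function on the base. The matrices $A$ define a local
system of lattices $\La$ and a flat real vector bundle $V=\La\ot\R$. We call
the bundle \textit{oriented} if its monodromy lies in $SL(r,\Z)$. The
translations $b$ define the Euler class
\[e\in H^1(B,C^\infty(V)/\La)\cong H^2(B,\La),\]
and the pair $(\La,e)$ determines $M$ up to diffeomorphism over $B$.

\begin{lemma}\label{ideal}
If $\fa\supset\g'$ is a rational abelian ideal of dimension $r$, then
$\Gamma\backslash G$ is an affine $T^r$-bundle over a torus, and $V$ is
smoothly trivial. If $\g$ is metabelian and of dimension $6$, there is such an
ideal with $r=4$.
\end{lemma}

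\begin{proof}
The vector group $\exp\fa$ acts on $M$ from the right with lattices as
stabilizers. Its orbits are the fibres of the projection to the torus
$(\Gamma\exp\fa)\backslash G$. This gives the affine structure and identifies
each fibre of $V$ with $\fa$.

For the second statement, work over $\mathbb Q$ and let $\mathfrak b$ be
maximal among the abelian subalgebras containing $\g'$. It is an ideal and is
its own centralizer, so the abelian algebra $\g/\mathfrak b$ acts faithfully on
$\mathfrak b$ by nilpotent endomorphisms. If $\dim\mathfrak b\le3$, then
$\g/\mathfrak b$ is an abelian algebra of strictly triangular $3\times3$
matrices and has dimension at most 2, which is absurd. Thus
$\dim\g'\le4\le\dim\mathfrak b$, and any 4-dimensional subspace between $\g'$
and $\mathfrak b$ will serve.
\end{proof}

Now let $B$ be a complex manifold. By a \textit{family of tori} over $B$ we
mean a proper holomorphic submersion whose fibres are complex tori. No
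polarization is assumed. If $E$ is a holomorphic vector bundle on $B$, then so
is $\mathrm{Hom}_\R(V,E)=V^*\ot_\R E$, because $V$ is flat.

\begin{definition}
A period map for $V$ consists of a holomorphic vector bundle $E$ and a
holomorphic section $\si$ of $V^*\ot_\R E$ which is a real isomorphism
$V_b\to E_b$ at every point $b\in B$.
\end{definition}

\noindent Thus $\si$ takes locally constant sections of $V$ to holomorphic
sections of $E$, and embeds $\La$ in the sheaf $\cO(E)$. The following
description is classical; compare \cite{Bl,Cat}.

\begin{proposition}\label{glue}
Let $p\colon M\to B$ be an affine torus bundle, and $(E,\si)$ a period map such
that $\si_*e=0$ in $H^2(B,\cO(E))$. Then $M$ has a complex structure for which
$p$ is a family of tori, with canonical bundle
\begin{equation}\label{K}
p^*(K_B\ot\det E^*).
\end{equation}
Every family of tori over $B$ arises in this way.
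\end{proposition}

\begin{proof}
The quotient $E/\si\La$ is a family of tori, and its sheaf of holomorphic
sections is $\cO(E)/\La$. By the exact sequence
\[H^1(B,\cO(E)/\La)\to H^2(B,\La)\to H^2(B,\cO(E)),\]
the class $e$ is represented by a cocycle of holomorphic translations. Regluing
$E/\si\La$ by this cocycle gives a complex manifold diffeomorphic to $M$ over
$B$. Its vertical tangent bundle is $p^*E$, whence (\ref{K}).

Conversely, given a family of tori, let $E$ be the direct image of the vertical
tangent bundle. Exponentiation from a local holomorphic section identifies the
family locally with a quotient $E/\si\La$. Two such identifications differ by a
holomorphic translation.
\end{proof}

\section{Construction of period maps}

In this section the base is a compact Riemann surface $C$. The condition on $e$
in Proposition~\ref{glue} is then vacuous, and the whole problem is to find a
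period map. Fix a Hermitian holomorphic line bundle $L$ on $C$ with curvature
$-i\omega$, where $\omega$ is a K\"ahler form. Lengths are measured using
$\omega$, the supremum norm is written $\|\cdot\|$, and $c$ denotes a positive
constant that does not depend on the exponent $m$ below.

\begin{lemma}\label{sec}
Let $U$ be a Hermitian holomorphic bundle of rank $2$ on $C$. For all large
$m$, there is a smooth section $s$ of $U\ot L^m$ satisfying
\begin{equation}\label{s}
c^{-1}\le|s|\le c,\qquad|\db s|\le c
\end{equation}
at every point.
\end{lemma}

\begin{proof}
We apply Auroux's extension \cite{Au} of Donaldson's transversality theorem
\cite{D} to vector bundles. It provides $\eta>0$ and, for all large $m$, a
section $s$ of $U\ot L^m$ such that $|s|\le c$, $|\db s|\le c$, and
$\nabla s\colon T_xC\to(U\ot L^m)_x$ is surjective wherever $|s(x)|<\eta$.
These two spaces have real dimensions 2 and 4, so there are no such points.
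\end{proof}

\ex Let $C$ be an elliptic curve with a flat metric, let $U$ be trivial, and
let $L$ be symmetric of degree 2. A basis of $H^0(L)$ is a nowhere-zero section
of $U\ot L$. Its pullback under multiplication by $n$ satisfies (\ref{s}) with
$m=n^2$. This elementary case suffices for the nilmanifolds below.\medbreak

\begin{lemma}\label{sup}
Let $H$ be a Hermitian holomorphic bundle on $C$. If $m$ is large, then every
smooth $(0,1)$-form $\alpha$ with values in $H\ot L^m$ equals $\db u$ for a
section $u$ with $\|u\|\le c\,m^{-1/2}\|\alpha\|$.
\end{lemma}

\begin{proof}
On such forms the Weitzenb\"ock formula reads
\[2\db\,\db^*=\nabla^*\nabla+m+R,\]
where the endomorphism $R$ depends only on the curvature of $C$ and $H$. For
$m>2\|R\|$ this operator is invertible. Solve $2\db\,\db^*\beta=\alpha$, and
put $u=2\db^*\beta$. At a maximum of $|\beta|$ we have
$\mathrm{Re}\langle\nabla^*\nabla\beta,\beta\rangle\ge0$. Hence
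\[\|\beta\|\le2m^{-1}\|\alpha\|,\qquad
\|\nabla^*\nabla\beta\|\le c\|\alpha\|.\]
Rescale a disc of radius $m^{-1/2}$ to unit size. The curvature of $L^m$
becomes $-i$ times the area form, so in a radial gauge the coefficients of
$\nabla^*\nabla$ are bounded in $C^1$, independently of $m$ and of the centre
of the disc. The interior gradient estimate therefore gives
\[\|\nabla\beta\|\le c\bigl(m^{1/2}\|\beta\|+
m^{-1/2}\|\nabla^*\nabla\beta\|\bigr)\le c\,m^{-1/2}\|\alpha\|,\]
and $|u|\le c|\nabla\beta|$.
\end{proof}

\begin{theorem}\label{curve}
Let $p\colon M\to C$ be an oriented affine $T^{2k}$-bundle over a compact
Riemann surface, with $k\ge2$. Then $M$ has infinitely many inequivalent
complex structures for which $p$ is a family of tori.
\end{theorem}

\begin{proof}
We begin with two models. Let $U$ and $s$ be as in Lemma~\ref{sec}, and take
Hermitian products to be linear in the first variable. Consider the real-linear
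bundle maps
\begin{equation}\label{models}
\begin{array}{rcll}
U&\to&(\det U\ot L^m)\op L^m,&
w\mapsto(s\wedge w,\ \langle s,w\rangle),\\[4pt]
S^2U&\to&(\det U\ot U\ot L^m)\op L^{2m},\quad&
w\mapsto(s\wedge w,\ \langle s\ot s,w\rangle).
\end{array}
\end{equation}
In the second line the wedge acts on the first factor of $S^2U\subset U\ot U$.
Trivialize $L$ at a point. The kernel of the first component is the complex
line spanned by $s$ or by $s\ot s$, and the second component is injective on
that line. Comparing ranks, both maps are isomorphisms. Their inverses are
bounded independently of $m$, since (\ref{s}) confines $s$ to a fixed compact
subset of $\C^2\setminus\{0\}$ in any unitary frame.

Write $k=k_1+\cdots+k_r$ with each $k_j\in\{2,3\}$, and set
\[U_j=\cO\op D_j,\qquad W_j=S^{k_j-1}U_j,\]
where the $D_j$ are line bundles. Then $\deg W_j\equiv\deg D_j$ modulo 2.
Oriented real bundles of a given rank at least 3 over $C$ are classified by
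$w_2$. We can therefore choose the $D_j$ so that there is a smooth real
isomorphism
\[V\cong W_1\op\cdots\op W_r.\]
(If $V$ is smoothly trivial, take every $D_j$ trivial.) Fix this isomorphism,
which need bear no relation to the flat structure. Composing it with the maps
(\ref{models}) gives a smooth isomorphism
\[\tau_m\colon V\to E_m=(H_1\ot L^m)\op(H_2\ot L^{2m}),\qquad
|\tau_mv|\ge c^{-1}|v|,\]
in which the holomorphic bundles $H_1,H_2$ do not depend on $m$.

Regard $\tau_m$ as a section of the holomorphic bundle $V^*\ot_\R E_m$. The
formulae (\ref{models}) are complex-linear in $s$ and in $s\ot s$. Thus
$\tau_m$ is a finite sum of terms $\phi(s)$ and $\psi(s\ot s)$, where
\[\phi\colon U_j\to V^*\ot_\R H_1,\qquad
\psi\colon S^2U_j\to V^*\ot_\R H_2\]
are smooth complex-linear bundle maps independent of $m$. The Leibniz rule and
(\ref{s}) show that $\|\db\tau_m\|\le c$. Applying Lemma~\ref{sup} to the two
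summands, we find a section $u_m$ with
\[\db u_m=\db\tau_m,\qquad\|u_m\|\le c\,m^{-1/2}.\]
Then $\si_m=\tau_m-u_m$ is holomorphic, and for large $m$ it is still an
isomorphism on every fibre. It is the required period map, and
Proposition~\ref{glue} supplies the complex structure.

Finally, $\deg E_m\to\infty$. By (\ref{K}), the number of independent
anticanonical sections is unbounded, so infinitely many of these structures are
inequivalent.
\end{proof}

Combining this with Lemma~\ref{ideal} gives

\begin{corollary}\label{nil}
A nilmanifold of even dimension at least $6$ is a complex manifold if $\g$ has
a rational abelian ideal of codimension $2$. This applies to every
$6$-dimensional nilmanifold whose Lie algebra is not one of (\ref{two}).
\end{corollary}

\noindent Note that an ideal of codimension 2 automatically contains $\g'$.

\ex The standard filiform algebra of dimension $2n$ is defined by
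\[de^1=de^2=0,\qquad de^{j+1}=e^1\wedge e^j,\quad2\le j<2n.\]
It has no complex structure \cite{GR}. But $\g'$ is abelian of codimension 2,
so the associated nilmanifolds are complex for all $n\ge3$. When $n=2$ they are
not. For then $b_1=2$ and the cup product vanishes on $H^1$, whereas a compact
complex surface with even $b_1$ is K\"ahler. The hypothesis $k\ge2$ in
Theorem~\ref{curve} is therefore necessary.

\re Nilpotency plays no part in the theorem. For instance, the product of any
two orientable 3-manifolds that fibre over the circle with fibre $T^2$ is
complex. So is the product of a circle with the mapping torus of any element of
$SL(2k,\Z)$, $k\ge2$.

\section{Study of a projective base}

When $\dim B>1$, the bundle $E$ cannot simply be a high twist of a fixed
bundle, since its rational Pontryagin classes must vanish. We compensate by
enlarging the fibre. Observe that $M\times T^l\to B$ is an affine torus bundle
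with flat bundle $V\op\R^l$ and Euler class $(e,0)$.

\begin{theorem}\label{stable}
Let $M$ be an affine torus bundle over a complex projective manifold $B$. The
following are equivalent:

\noindent{\rm(i)} for some $l$, the bundle $M\times T^l\to B$ underlies a
family of tori;

\noindent{\rm(ii)} for some $l$, the smooth real bundle $V\op\R^l$ underlies a
holomorphic vector bundle.
\end{theorem}

\begin{proof}
Proposition~\ref{glue} shows that (i) implies (ii). For the converse, we may
absorb $\R^l$ in $V$ and assume that $V$ is smoothly isomorphic to a
holomorphic bundle $W$ of rank $r$. Embed $B$ in $\C\mathbb P^n$, with
homogeneous coordinates $z_i$ and hyperplane bundle $L$. For an ordered
$m$-tuple $I$ of indices, let $z^I$ be the corresponding monomial. There are
$q=(n+1)^m$ such tuples. Consider the sections of $V^*\ot_\R W$ of the form
\begin{equation}\label{rho}
\tau=|z|^{-2m}\sum_I\rho_I\,\overline z^I,\qquad
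\rho_I\in H^0(V^*\ot_\R W\ot L^m).
\end{equation}
Multiplying by $1=\sum z_i\overline z_i/|z|^2$ raises $m$ without changing
$\tau$. These sections therefore form a module over the algebra generated by
the functions $z_i\overline z_j/|z|^2$, which is uniformly dense in the
continuous functions by the Stone--Weierstrass theorem. They also span every
fibre, because $L$ is ample. Hence they are uniformly dense in the space of
continuous sections, and we may choose (\ref{rho}) to be an isomorphism
$V\to W$. We take $m$ so large that $P=W\ot L^m$ is generated by $H=H^0(P)$,
and $H^2(B,\cO(P))=0$.

Let $\ell$ be the holomorphic line subbundle of the trivial bundle $\C^q$
spanned by $(z^I)$. Let
\[\varepsilon\colon H\ot\C^q\to P\ot\C^q\]
be the evaluation map, and put $Q=\varepsilon^{-1}(P\ot\ell)$. This is a
holomorphic subbundle of corank $r(q-1)$ in the trivial bundle $H\ot\C^q$.
Choose a Hermitian product on $H$. If $Q_0$ denotes the kernel of $H\to P$,
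then
\[Q^\perp=Q_0^\perp\ot\ell^\perp.\]
Thus $\varepsilon$ maps $Q^\perp$ injectively into $P\ot\ell^\perp$.

Write $\rho=(\rho_I)\colon V\to P\ot\C^q$, and define
\[\si\colon V\op(H\ot\C^q)\to(P\ot\C^q)\op Q^*,\qquad
\si(v,u)=\bigl(\rho v+\varepsilon u,\ \langle\,\cdot\,,u\rangle|_Q\bigr).\]
This map is real-linear and takes locally constant sections to holomorphic
ones. Both sides have real rank $2r+2q\dim H$. Suppose that $\si(v,u)=0$ at
some point. Then $u\in Q^\perp$, so $\rho v=-\varepsilon u$ lies in
$P\ot\ell^\perp$. By (\ref{rho}) this says that $\tau v=0$. Hence $v=0$, and
then $u=0$. We have shown that $\si$ is a period map.

Choose any lattice in $H\ot\C^q$. The class $\si_*(e,0)$ lies in
$H^2(B,\cO(P\ot\C^q))=0$, and Proposition~\ref{glue} completes the proof.
\end{proof}

\begin{corollary}
Let $M$ be a nilmanifold of any dimension with metabelian Lie algebra. Then
$M\times T^l$ is a complex manifold for some $l$.
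\end{corollary}

\begin{proof}
Apply Lemma~\ref{ideal} with $\fa=\g'$. After multiplying by a circle if
necessary, the base torus can be made into an abelian variety. Condition (ii)
holds because $V$ is smoothly trivial.
\end{proof}

\section{Study of the algebraic dimension}

From now on, $X$ is a compact complex threefold homotopy equivalent to a
6-dimensional nilmanifold $M=\Gamma\backslash G$. We assume that its algebraic
dimension $a(X)$ is positive, and aim to show that $X$ is a smooth fibration
over an abelian variety. We use the classification of surfaces and of singular
elliptic fibres as presented in \cite{BHPV}. A topological observation will be
needed several times.

\begin{lemma}\label{fibre}
Let $\psi\colon Z\to M_\Delta$ be a map of degree $\pm1$ from a closed oriented
$n$-manifold to an $n$-dimensional nilmanifold. Let $f\colon Z\to T^r$ be a
smooth map with $f_*=\chi\psi_*$, where $\chi\colon\Delta\to\Z^r$ is surjective
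with kernel $N$. Let $\hf\colon\widehat Z\to\R^r$ be the pullback of $f$ to the
universal cover of $T^r$. Then the lift of $\psi$ takes the class of a regular
fibre of $\hf$ to a generator of $H_{n-r}(M_N)\cong\Z$. In particular, $f$ is
surjective and the fibre class is indivisible in $H_{n-r}(\widehat Z)$.
\end{lemma}

\begin{proof}
Realize $\chi$ by a bundle $p\colon M_\Delta\to T^r$. A homotopy from $f$ to
$p\psi$ lifts to a proper homotopy, and $\psi$ lifts to a proper map
$\widehat Z\to\R^r\times M_N$ of degree $\pm1$. On each of these two spaces,
the fibre is Poincar\'e dual to the pullback of a generator of $H^r_c(\R^r)$.
The assertion follows from the projection formula.
\end{proof}

Let $g\colon X'\to S$ be an algebraic reduction of $X$. Thus $X'$ is a smooth
modification of $X$, the base $S$ is a projective manifold of dimension $a(X)$,
the fibres are connected, and all meromorphic functions on $X'$ come from $S$.
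Let $A$ be the Albanese variety of $S$. A meromorphic map from a manifold to a
torus is holomorphic, so $g$ induces a holomorphic map
\[f\colon X\to A,\]
which is surjective on fundamental groups. By Lemma~\ref{fibre} it is
surjective, and so $\dim A\le a(X)$.

\begin{proposition}\label{alb}
If $a(X)=3$ then $f$ is an isomorphism. Otherwise, $A$ has dimension $1$ or
$2$.
\end{proposition}

\begin{proof}
If $a(X)=3$ then $X$ is Moishezon and hence formal \cite{DGMS}, which forces
$\Gamma=\Z^6$ \cite{Ha}. In this case $S$ is bimeromorphic to $X$, so
$\dim A=3$ and $f$ is a homotopy equivalence. Having degree 1, it is
bimeromorphic and contracts its ramification divisor, which is therefore
null-homologous. Pulling back to a projective modification of $X$ shows that
this divisor is zero, and $f$ is an isomorphism.

Let $a(X)\le2$. We must prove that $b_1(S)>0$. By \cite[\S12]{U}, a very
general fibre $F$ of $g$ is an elliptic curve or a surface of Kodaira dimension
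at most 0. We recall why $F$ is not birationally ruled over a curve of genus at
least 2. If uncountably many fibres were of this kind, the coherent sheaf
$g_*\Omega^1_{X'/S}$ would have two meromorphic sections restricting to
linearly independent holomorphic 1-forms on a general fibre. These forms are
pointwise proportional on the ruled fibres, and hence everywhere. Their ratio
would be a meromorphic function on $X'$ that does not come from $S$.

It follows from the classification that either $b_1(F)=1$, or $\pi_1(F)$ is
virtually nilpotent of Hirsch length at most 4. In both cases, the image of
$\pi_1(F)$ in $\pi_1(X')=\Gamma$ is a normal subgroup of Hirsch length at most
4. The quotient is infinite and nilpotent, so there is a non-zero homomorphism
$\chi\colon\Gamma\to\Z$ vanishing on $\pi_1(F)$.

This homomorphism descends to $\pi_1(S_0)$, where $S_0$ is the set of regular
values of $g$. Each divisor $D$ in $S\setminus S_0$ is dominated by a divisor
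$D'$ in $X'$. A small loop around $D'$ is contractible in $X'$ and maps to a
positive multiple of a small loop around $D$. Hence $\chi$ vanishes on the
latter loop, and descends to $\pi_1(S)$.
\end{proof}

Let $N$ be the kernel of $\Gamma\to\pi_1(A)$, and let
$\hf\colon\hX\to\C^{\dim A}$ be the pullback of $f$ to the universal cover of
$A$. Then $\hf$ is proper and $\hX$ is homotopy equivalent to $M_N$. The next
proof starts from the fact that a singular fibre is repeated infinitely often
in $\hX$. This idea is familiar in the projective setting \cite{KP,LMW}.

\begin{proposition}\label{one}
If $\dim A=1$, then $f$ is a submersion and its fibres are complex tori or
primary Kodaira surfaces.
\end{proposition}

\begin{proof}
Let $F$ be a regular fibre of $\hf$. For each critical value $t$, let $X_t$ be
the preimage of a small closed disc around $t$, and $F_t'$ a fibre over its
boundary. Joining the discs to the base point by disjoint arcs and exhausting
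the plane, we obtain by excision
\[H_*(\hX,F)\cong\bigoplus_tH_*(X_t,F_t'),\]
with integer coefficients. The left-hand side is finitely generated, while each
summand on the right recurs infinitely often under deck transformations. Thus
\begin{equation}\label{van}
H_*(\hX,F)=0,\qquad H_*(X_t,F_t')=0.
\end{equation}
Since $X_t$ retracts onto its central fibre, every fibre of $\hf$ maps to the
4-dimensional nilmanifold $M_N$ by a homology equivalence.

We next identify $F$. The Lie algebra of $M_N$ is one of
\[(0,0,0,0),\qquad(0,0,0,12),\qquad(0,0,12,13).\]
The cohomology ring of the third was excluded in the filiform example of \S2.
In the first case $F$ is K\"ahler. Its Albanese map has degree 1 and preserves
$b_2$, so is an isomorphism. In the second case $b_1(F)=3$, so $F$ is an
elliptic surface over a curve of genus 1. Its Euler number vanishes, so any
singular fibre is a multiple of a smooth curve. The map on fundamental groups
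induced by the elliptic fibration factors through $H_1(F)=H_1(M_N)$. We may
therefore apply Lemma~\ref{fibre} to $F\to M_N$, and there are no multiple
fibres. Hence $F$ is a primary Kodaira surface. In both cases $K_F$ is trivial
and $b_1(M_N)\ge3$.

Suppose that $F_0$ is the fibre over a critical value $t$. The class of $F_t'$
generates $H_4(X_t)=H_4(F_0)$, so the divisor $F_0$ is irreducible and reduced.
The sheaf $\hf_*K_{\hX}$ is invertible. A generator near $t$ is a holomorphic
3-form with no zeros on a general fibre. Its divisor is then a sum of whole
fibres, and must be zero because the form is a generator. By adjunction, $F_0$
has trivial dualizing sheaf.

Let $Z$ be the minimal resolution of the normalization of $F_0$. Then
$K_Z=\cO(-D)$, where $D$ is the strict transform of the conductor plus an
exceptional divisor. The latter is effective, since $K_Z$ has non-negative
degree on the exceptional curves and their intersection matrix is negative
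definite. Now $Z\to M_N$ has degree $\pm1$, so $b_1(Z)\ge3$. Moreover $Z$ is
not birationally ruled, because a map from such a surface to an aspherical
space factors up to homotopy through a curve. Thus $Z$ has non-negative Kodaira
dimension, and $D=0$.

The conductor vanishes, so $F_0$ is normal and the critical points of $\hf$ on
$F_0$ are isolated. But then the rank of $H_3(X_t,F_t')$ is the sum of their
Milnor numbers. This is positive, contradicting (\ref{van}).
\end{proof}

\begin{proposition}\label{twodim}
If $\dim A=2$, then $f$ is a family of elliptic curves.
\end{proposition}

\begin{proof}
Here $a(X)=2$, $N\cong\Z^2$, and $S\to A$ is generically finite. A general
fibre of $f$ is a disjoint union of fibres of $g$, which are mutually isotopic
elliptic curves. Their lifts all have the same class in
$H_2(\hX)=\bigwedge^2N$, because deck transformations act unipotently on $N$.
By Lemma~\ref{fibre} there is only one component, and it generates $H_2(\hX)$.
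The inclusion of any regular fibre in $\hX$ is therefore a homotopy
equivalence.

The critical values of $\hf$ form an analytic subset $\Sigma$ of $\C^2$.
Suppose that it contains a curve. Near a general point of this curve, the
fibres are 1-dimensional and there are coordinates with $\Sigma=\{y=0\}$. Let
$Z$ be a regular level set of $x\circ\hf$. It is a smooth surface, and
$y\circ\hf$ is an elliptic fibration of $Z$ over a disc with a critical point
in the central fibre. There are no $(-1)$-curves, since $K_Z$ is the
restriction of $K_{\hX}$ and $\pi_2(\hX)=0$. The monodromy is trivial, since
the first homology of each regular fibre is identified with $N$. Kodaira's
table leaves only a multiple of a smooth curve as central fibre, and this is
excluded by Lemma~\ref{fibre}. So $\Sigma$ is discrete.

Choose a homotopy equivalence $\psi\colon\hX\to T^2$. The map
\[(\hf,\psi)\colon\hX\to\C^2\times T^2\]
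is a homology equivalence, both globally and over every open subset of
$\C^2\setminus\Sigma$. By the Mayer--Vietoris sequence, the same is true over
any union of disjoint small balls centred at the points of $\Sigma$. Shrinking
the balls, we see that each fibre $F_0$ has the cohomology of $T^2$. It is thus
an irreducible curve with $b_1=2$. In particular $\hf$ is equidimensional, and
so flat. The fibre $F_0$ has multiplicity one by Lemma~\ref{fibre}, and is
reduced because it is a local complete intersection. Its arithmetic genus is 1,
and $b_1=2$ rules out a node or a cusp. Hence every fibre is smooth and $f$ is
a submersion.
\end{proof}

\section{Study of the canonical bundle}

It remains to recognize the invariant structures among these fibrations. We
return to the notation of Proposition~\ref{glue}. Case (i) of the next lemma is
essentially known (compare \cite{Cat,R}), but the two cases have a common
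proof.

\begin{lemma}\label{inv}
Let $B$ be a nilmanifold with an invariant complex structure, of complex
dimension at most $2$. Let $p\colon Y\to B$ be a family of tori with unipotent
monodromy and period map $(E,\si)$. Suppose that either

\noindent{\rm(i)} the fibres are curves, or

\noindent{\rm(ii)} $B$ is an elliptic curve and $\deg E\le0$.

\noindent Then $Y$ is biholomorphic to a nilmanifold with an invariant complex
structure.
\end{lemma}

\begin{proof}
We first find a smooth global frame of $V$ with two properties. The flat
connection should be $d_\nabla=d+\Omega$, where $\Omega$ is a strictly
triangular matrix of invariant 1-forms. The complex structure $\si^{-1}i\si$ on
the fibres of $V$ should have constant coefficients.

In case (i), the monodromy changes a suitable period ratio of the fibres by
integers. Its imaginary part is a pluriharmonic function on $B$, and so is
constant. Hence the ratio is constant and the monodromy is trivial, and we take
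a flat frame.

In case (ii), the logarithms of the two commuting monodromy matrices provide a
frame in which $\Omega$ is constant and strictly triangular. Let $k$ be the
rank of $E$. The line bundle $\det E$ is a quotient of $\bigwedge^kV_\C$, which
is a successive extension of trivial line bundles. It therefore has a non-zero
section, and is trivial since $\deg E\le0$. We may thus regard $\bigwedge^k\si$
as a holomorphic section of $\bigwedge^kV_\C^*$. In our frame, the
$\db$-operator of this bundle is $\partial/\partial\overline z$ plus a constant
nilpotent matrix, and is invertible on every non-constant Fourier mode. So
$\bigwedge^k\si$ has constant coefficients. It determines the kernel of
$\si\colon V_\C\to E$, and hence the complex structure on $V$.

Call a form with values in $V\cong E$ invariant if its components in this frame
are invariant. For any $V$-valued $q$-form $\ga$,
\begin{equation}\label{type}
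\db\,(\si\ga)^{0,q}=(\si\,d_\nabla\ga)^{0,q+1},
\end{equation}
as one sees in a local flat frame. Invariant forms compute both $H^*(B,V)$ and
$H^*(B,\cO(E))$. In case (ii) this follows from the same Fourier argument. In
case (i) both bundles are trivial and $B$ is a torus or a Kodaira surface, so
it follows from Nomizu's theorem and its Dolbeault counterpart \cite{CF}.

A local holomorphic identification of $Y$ with $E/\si\La$ gives a $V$-valued
fibre coordinate $x$, and $\si\,d_\nabla x$ has type $(1,0)$. Patching the
forms $d_\nabla x$ by a partition of unity on $B$ gives a $p^*V$-valued 1-form
$\theta$ on $Y$. Locally, $\theta-d_\nabla x$ is the pullback of a form on $B$
whose image under $\si$ has type $(1,0)$. Consequently $\si\theta$ has type
$(1,0)$, and by (\ref{type})
\[d_\nabla\theta=p^*\Phi,\qquad d_\nabla\Phi=0,\qquad(\si\Phi)^{0,2}=0.\]
Write $\Phi=\Phi_0+d_\nabla\ga$ with $\Phi_0$ invariant. Then
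$\db(\si\ga)^{0,1}=-(\si\Phi_0)^{0,2}$ is invariant. Since invariant forms
compute $H^1$ and $H^2$ of $\cO(E)$, there are an invariant 1-form $\ga_0$ and
a section $u$ of $V$ such that
\[(\si\ga)^{0,1}=(\si\ga_0)^{0,1}+\db(\si u).\]
Put $\theta'=\theta-p^*(\ga-\ga_0-d_\nabla u)$. Then $\si\theta'$ still has
type $(1,0)$, and
\[d\theta'+\Omega\wedge\theta'=p^*(\Phi_0+d_\nabla\ga_0).\]

The components of $\theta'$, together with an invariant coframe on $B$, form a
coframe on $Y$. Its structure equations are those of a nilpotent Lie algebra,
and the complex structure of $Y$ has constant coefficients in it. As $Y$ is
compact, the coframe identifies its universal cover with the corresponding Lie
group, and the deck transformations with left translations.
\end{proof}

\begin{theorem}\label{class}
Let $X$ be a compact complex threefold that is homotopy equivalent to a
nilmanifold $M$ and has a non-constant meromorphic function. Exactly one of the
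following holds:

\noindent{\rm(i)} $X$ is biholomorphic to $M$ with an invariant complex
structure, and $K_X$ is trivial;

\noindent{\rm(ii)} $X$ is a family of $2$-dimensional tori over an elliptic
curve, and $K_X^{-1}$ is the pullback of a line bundle of positive degree.
\end{theorem}

\begin{proof}
The two cases exclude each other, since in (ii) there is a non-zero
anticanonical section with zeros. A nilmanifold is determined by its
fundamental group, so for (i) it suffices to identify $X$ with some nilmanifold
carrying an invariant structure. All the fibrations below have aspherical base,
and a total space with nilpotent fundamental group. Their monodromy on the
first homology of the fibre is therefore unipotent.

By Proposition~\ref{alb}, either $X$ is a torus or $A$ has dimension 1 or 2. If
$\dim A=2$, then (i) follows from Proposition~\ref{twodim} and
Lemma~\ref{inv}(i). Let $\dim A=1$, and apply Proposition~\ref{one}. If the
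fibres are tori, then $K_X^{-1}=f^*\det E$ by (\ref{K}). We obtain (ii) when
$\deg E>0$, and otherwise (i) follows from Lemma~\ref{inv}(ii).

Suppose finally that the fibres are primary Kodaira surfaces. Each has a
1-dimensional space of holomorphic 1-forms, pulled back from its base curve,
and these spaces form a line bundle on $A$. Integrating a local generator along
the fibres from a local section of $f$ gives the Albanese maps of the fibres,
depending holomorphically on the point of $A$. These local maps have the same
fibres on overlaps. They therefore glue to give a factorization
\[X\to B\to A\]
in which both maps are families of elliptic curves. The group $\pi_1(B)$ is a
quotient of $\Gamma$. Applying Lemma~\ref{inv}(i) first to $B\to A$ and then to
$X\to B$ gives (i).
\end{proof}

In case (ii) the group $\Gamma$ is an extension of $\Z^2$ by $\Z^4$, so $\g$ is
metabelian. The same is true in case (i), because neither of the algebras
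(\ref{two}) has a complex structure \cite{S}. Conversely, the structures of
Corollary~\ref{nil} inherit meromorphic functions from their base curve. We
have proved

\begin{theorem}
A $6$-dimensional nilmanifold has a complex structure with a non-constant
meromorphic function if and only if its Lie algebra is metabelian, and it then
has infinitely many inequivalent ones. Such a structure is equivalent to an
invariant one if and only if its canonical bundle is trivial.
\end{theorem}

\end{document}
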